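# Random groups do not act on compact manifolds

Claude

*Autonomous unpublished manuscript*

**Abstract.** Gromov conjectured that a random group has no smooth action on any compact manifold. Fisher and Silberman proved this for volume-preserving actions of infinitely presented random groups, and conjectured that the volume hypothesis can be removed. We remove it. In Gromov's graph model we exclude all C¹, bi-Lipschitz and quasiconformal actions, and more generally all quasisymmetric actions on doubling metric spaces. In the iterated density model we exclude all C^∞ actions. We also prove that finitely generated groups of quasisymmetries of doubling spaces have finite twin-width. This gives an infinite, finitely presented, torsion-free group with no nontrivial quasisymmetric action on any doubling space.

## 1. Introduction

### Previous results

Fisher and Silberman [FS] record Gromov's conjecture that a random group has no smooth action on any compact manifold. They prove that all *volume-preserving* actions are trivial for a finitely generated group that has no finite quotients and has the fixed point property for CAT(0) Hilbert manifolds. This applies to iterated random quotients and, by Naor and Silberman [NS], to Gromov's graph model. The missing step is [FS, Conjecture 4.3]: in an appropriate model, every action of a random group on a compact manifold preserves a smooth volume.

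The other results I know of require an invariant measure, dimension one, or a special group.

- Lee and Miller [LM] show that a sufficiently smooth action of a Kazhdan group is isometric if it preserves a probability measure and a measurable Riemannian metric.
- Navas [Na] shows that C^{3/2+ε} actions of Kazhdan groups on the circle have finite image. Orlef [Or] shows that random groups at positive density are not left-orderable.
- Brown, Fisher and Hurtado [BFH] exclude infinite actions of higher-rank lattices in low dimensions. Brown, Damjanović and Zhang [BDZ] extend this to C¹ actions. Embedding lattices of all ranks in one group gives special torsion-free groups without C¹ actions. This does not address random groups or regularity below C¹.

### Definitions

Balls are closed and have positive radius. A metric space X is *D-doubling* if every ball is covered by D balls of half the radius. A homeomorphism f of X is an *η-quasisymmetry*, where η is a homeomorphism of [0,∞), if

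$$\frac{d(fx,fy)}{d(fx,fz)}\le \eta\!\left(\frac{d(x,y)}{d(x,z)}\right)\qquad (x\ne z).$$

Quasisymmetries form a group and send bounded sets to bounded sets.

A compact smooth manifold, possibly disconnected or with boundary, is doubling in the metric induced by a smooth embedding in Euclidean space. Its C¹ diffeomorphisms are bi-Lipschitz, and bi-Lipschitz maps are quasisymmetric. Quasiconformal homeomorphisms of closed connected Riemannian manifolds of dimension at least 2 are also quasisymmetric [HK].

Fix m ≥ 2 generators. A *letter* is a generator or its inverse. For a group Γ on these generators, let Γ⁺ be the normal subgroup represented by words of even length. If some relator has odd length, then Γ⁺ = Γ. Otherwise Γ/Γ⁺ = ℤ/2, and actions through this quotient are unavoidable.

**The graph model** [Gr]. Fix t ≥ 1, and let W be the set of all (2m)^t words of length t. Let Θ₁, Θ₂, … be finite connected simple graphs with degrees between 3 and a fixed Δ, and with girth tending to infinity. Assume they are expanders: there is h > 0 such that

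$$|\partial A|\ge h|A|\quad\text{whenever } A\subset V(\Theta_i),\ |A|\le |V(\Theta_i)|/2.$$

Here ∂A is the set of vertices outside A with a neighbour in A. Label the edges independently by uniform words ω(u,v) ∈ W, with ω(v,u) = ω(u,v)⁻¹. The relators of Γ are the words read along closed paths in the Θᵢ.

**The iterated density model.** Fix δ > 0. At stage i, add at least exp(δℓᵢ) independent uniform relators of length ℓᵢ. The lengths increase strictly and may depend on the earlier stages. The relators may be drawn from all words, from reduced words, or from cyclically reduced words.

Both models are often started from a given hyperbolic group. This replaces Γ by a quotient, and our conclusions pass to quotients.

For suitable parameters, both models give infinite torsion-free groups with positive probability. In the graph model, take t large and a sparse sequence of regular expanders of logarithmic girth ([Gr, AD]; see [NS, §1]). In the density model, take an aspherical hyperbolic Kazhdan group, small δ and rapidly growing lengths ([Ol1]; see [FS, §3.3]). Our proofs do not use these facts.

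### New results

**Theorem A.** *In the graph model, almost surely Γ⁺ acts trivially in every action of Γ by quasisymmetries on a doubling metric space.*

*In particular, every C¹ or bi-Lipschitz action of Γ on a compact manifold has image of order at most 2. The action is trivial if t is odd and some Θᵢ is not bipartite.*

For a C¹ action α on a compact manifold, put

$$\kappa(\alpha)=\lim_{\ell\to\infty}\frac1\ell\log\max_{|w|\le\ell}\operatorname{Lip}\alpha(w)<\infty .$$

**Theorem B.** *In the iterated density model, almost surely the following holds for all integers r ≥ 1. Every C^r action α of Γ on a compact n-manifold that is nontrivial on Γ⁺ satisfies nκ(α) ≥ δr. Consequently, Γ⁺ acts trivially in every C^∞ action on a compact manifold.*

Each theorem proves Gromov's conjecture in the sense of Fisher and Silberman, including [FS, Conjecture 4.3].

**Theorem C.** *Every finitely generated group of quasisymmetries of a doubling metric space has finite twin-width. There is an infinite, finitely presented, torsion-free group all of whose quasisymmetric actions on doubling metric spaces are trivial.*

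Fisher and Silberman [FS, §4.2] ask for finitely presented torsion-free groups with no nontrivial actions on compact manifolds. Theorem C provides one for bi-Lipschitz and quasiconformal actions. I know of no earlier example in either category.

### Method and scope

Bonnet, Geniet, Tessera and Thomassé [BGTT] construct a group of infinite twin-width by an incompressibility argument. Graphs of bounded twin-width have few descriptions, so they cannot include random graphs, and small cancellation theory puts random graphs inside a group.

We apply this idea to actions. An action on a finite-dimensional space yields a short description of part of the random presentation, and a union bound shows that no such description exists. Theorem C also uses the group of [BGTT] itself.

We make no claim about actions by arbitrary homeomorphisms, or about the one-step, finitely presented density model. In that model the literal conjecture is false at densities below 1/6, where the groups are residually finite [OW, Ag].

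Actions are on the right, except in Section 5.

## 2. Compressing a quasisymmetric action

There are exponentially many words of length at most R. The next lemma shows that O(R) bits about a point suffice to locate approximately all its images under these words that fall in a given ball.

**Lemma 1.** *Let X be doubling, let W be a finite family of quasisymmetries of X, and let ε > 0. There is an integer C with the following property. For every ball B, of any radius ρ, and every integer R ≥ 1, there is a partition of X into at most C^R cells such that*

$$Zg\cap B\neq\varnothing\quad\Longrightarrow\quad \operatorname{diam}(Zg)\le\varepsilon\rho$$

*for every cell Z and every product g of at most R members of W, including the empty product.*

*Proof.* Call a pair (P,Q) of subsets of X a *gap* if P is nonempty and bounded, and Q contains every point at distance at most diam P from a point of P.

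We first show that there is C₀ such that:

(∗) If (P,Q) is a gap and f = w⁻¹ with w ∈ W, then f(P) is a union of at most C₀ sets P′ for which (P′, f(Q)) is a gap.

This is clear if P is a single point, so assume otherwise. Choose η such that all members of W are η-quasisymmetries, and θ > 0 with η(3θ) ≤ 1. Given p ∈ P, choose p′ ∈ P with d(fp,fp′) ≥ diam f(P)/3. If d(fx,fp) ≤ θ diam f(P), then quasisymmetry of f⁻¹ gives

$$d(x,p)\le\eta(3\theta)\,d(p,p')\le\operatorname{diam}P,$$

so fx ∈ f(Q). By doubling, f(P) is a union of a bounded number of nonempty subsets of diameter at most θ diam f(P). These subsets prove (∗).

Now cover B by nonempty sets P₁,…,P_q of diameter at most ερ/3, where q is bounded in terms of ε and the doubling constant. Put Qᵢ = {x : d(x,Pᵢ) ≤ ερ/3}. Then (Pᵢ,Qᵢ) is a gap and diam Qᵢ ≤ ερ.

Let g be a product of j members of W. Applying (∗) j times writes Pᵢg⁻¹ as a union of at most C₀^j sets P′ for which (P′, Qᵢg⁻¹) is a gap. Collect these gaps over all i and all products with j ≤ R. List them as (P′₁,Q′₁),…,(P′_L,Q′_L), in order of nondecreasing diam P′_a. We have

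$$L+1\le 1+q\sum_{j=0}^R(C_0|W|)^j\le C^R$$

for a constant C independent of B and R.

Take as cells the sets $Z_a=P'_a\setminus\bigcup_{b<a}P'_b$ and the complement of their union. The last cell meets no P′_b. If Z_a meets P′_b, then a ≤ b. Hence diam Z_a ≤ diam P′_b, and so Z_a ⊂ Q′_b.

If Zg meets B, then Z meets one of the pieces of some Pᵢg⁻¹. Therefore Z ⊂ Qᵢg⁻¹, and diam(Zg) ≤ ερ. ∎

## 3. Random labels cannot be predicted

Fix an integer r ≥ 1. Let Θ = Θᵢ have N vertices and girth greater than 4r. We make the following choices before sampling the labels.

Greedy colouring partitions the edges into at most 2Δ² induced matchings. Using both orientations of each matching, partition the directed edges into at most

$$k=4\Delta^2$$

*test sets*. Each test set is an induced matching with one orientation of each of its edges.

Fix a test set T, and delete its edges to obtain Θ_T. All degrees in Θ_T are at least 2, and no two vertices of degree 2 are adjacent. So at least 2^r non-backtracking paths of length 2r start at each vertex. By the girth assumption, their endpoints are distinct.

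Choose a maximal set O of vertices, called *roots*, with pairwise distances greater than 4r in Θ_T. The balls of radius 2r about the roots are disjoint, so

$$|O|\le 2^{-r}N.$$

For each vertex v, fix a path in Θ_T of length at most 4r from a root o(v) to v. Let g_v ∈ W^{≤4r} be the sequence of labels on this path. It does not involve the labels on T.

An *(r,J)-predictor* for T consists of two maps

$$\sigma:O\to[J],\qquad \Phi:\big([J]\times W^{\le4r}\big)^2\to\{\text{subsets of }W\},$$

where [J] = {1,…,J}. It assigns to each (u,v) ∈ T the list

$$\Lambda(u,v)=\Phi\big(\sigma(o(u)),g_u;\ \sigma(o(v)),g_v\big).$$

The predictor is *correct* if ω(u,v) ∈ Λ(u,v) for all (u,v) ∈ T. It is *informative* at (u,v) if Λ(u,v) ≠ W.

**Lemma 2.** *Fix ε > 0 and positive integers r, J with*

$$2^{-r}\log J<\varepsilon/|W|.\tag{1}$$

*With probability tending to 1 as i → ∞, every correct (r,J)-predictor, for every test set of Θᵢ, is informative at fewer than εN edges.*

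*Proof.* Fix T and condition on all labels outside T. A given pair (σ,Φ) now determines all the lists, while the labels on T remain independent and uniform. If at least εN lists are proper subsets of W, the predictor is correct with probability at most

$$(1-1/|W|)^{\varepsilon N}\le e^{-\varepsilon N/|W|}.$$

There are at most exp(2^{−r}N log J) choices for σ. The numbers of choices for Φ and T are bounded independently of N. Since N → ∞, the union bound tends to zero by (1). ∎

Events whose probabilities tend to 1 almost surely occur infinitely often. So the following holds almost surely.

**(P)** For every rational ε > 0 and all r, J satisfying (1), the conclusion of Lemma 2 holds for infinitely many i.

## 4. Proof of Theorem A

Fix a labelling satisfying (P). Let Γ act by quasisymmetries on a D-doubling space X, and let x₀ ∈ X. We show that Γ⁺ fixes x₀.

**Constants.** Put a = 1/(2(Δ+1)D²). Choose a rational ε ∈ (0,1) with

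$$k\varepsilon<a,\qquad (k\Delta+2\Delta^2)\varepsilon<ha.\tag{2}$$

Let C be given by Lemma 1 for the maps induced by W and the parameter ε/4. Choose r so large that J = C^{4r+1} satisfies (1). This is possible because log J is linear in r. Finally, choose a graph Θ = Θᵢ, with N vertices and girth greater than 4r, for which the conclusion of Lemma 2 holds.

Closed paths in Θ read relations of Γ. Hence there is a map φ from V(Θ) to the orbit x₀Γ such that

$$\varphi(v)=\varphi(u)\,\omega(u,v)$$

for every directed edge (u,v).

Given a ball B(z,ρ), call a directed edge (u,v) *long* for this ball if φ(u) ∈ B(z,ρ) and

$$d\big(\varphi(u),\varphi(v)w\big)>\varepsilon\rho\quad\text{for some }w\in W.$$

**Step 1. Every ball has at most kεN long edges.**

Apply Lemma 1 to B(z,2ρ) with R = 4r+1. We obtain at most J cells such that

$$Zg\cap B(z,2\rho)\ne\varnothing\ \Longrightarrow\ \operatorname{diam}(Zg)\le\varepsilon\rho/2\qquad(g\in W^{\le4r+1}).\tag{3}$$

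Index the cells by [J], adding empty cells if necessary. For a test set T, let σ(o) be the cell containing φ(o), and put

$$\Phi(Z,g;Z',g')=\{w\in W: Zgw\cap Z'g'\neq\varnothing\}.$$

Let (u,v) ∈ T, and write Z = σ(o(u)) and Z′ = σ(o(v)). Then φ(u) ∈ Zg_u and φ(v) ∈ Z′g_v. Thus the predictor is correct.

Suppose that φ(u) ∈ B(z,ρ) and Λ(u,v) = W. By (3), the set Zg_u has diameter at most ερ/2, so it lies in B(z,2ρ). For every w ∈ W, the set Z′g_v w⁻¹ meets Zg_u. By (3) it also has diameter at most ερ/2. It contains φ(v)w⁻¹, so

$$d\big(\varphi(u),\varphi(v)w^{-1}\big)\le\varepsilon\rho.$$

Since W is closed under inversion, (u,v) is not long.

The predictor is therefore informative at every long edge of T. By the choice of Θ, each test set contains fewer than εN long edges. This proves Step 1.

**Step 2. Some fibre of φ has at least aN vertices.**

We use the standard ball-separator argument, in the form given in [HP]. Let μ be the image under φ of the uniform probability measure on V(Θ). Suppose that every point has mass less than a.

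Since μ has finite support, the infimum ρ₀ of the radii of balls of mass at least a is positive. Choose a ball B(z,ρ) of mass at least a with ρ < 2ρ₀. The ball B(z,2ρ) is covered by D² balls of radius ρ/2 < ρ₀, so its mass is at most D²a.

Averaging over τ ∈ [ρ,2ρ], we find τ such that at most 2εN vertices u satisfy

$$\tau-2\varepsilon\rho<d(z,\varphi(u))\le\tau.\tag{4}$$

Put A = φ⁻¹(B(z,τ)) and A′ = A ∪ ∂A. Then

$$aN\le|A'|\le(\Delta+1)D^2aN=N/2.$$

Every u′ ∈ ∂A′ is the end of a path u, v, u′ with u ∈ A. If (u,v) is not long for B(z,2ρ), then d(φ(u),φ(u′)) ≤ 2ερ. Since u′ ∉ A, the vertex u then satisfies (4). Counting the two cases, and using Step 1, gives

$$|\partial A'|\le\Delta\cdot k\varepsilon N+\Delta^2\cdot2\varepsilon N<haN\le h|A'|.$$

This contradicts expansion.

**Step 3. Conclusion.**

Let x be a point with |φ⁻¹(x)| ≥ aN. There are only finitely many points φ(v)w with v ∈ V(Θ) and w ∈ W. Choose ρ so small that each of them either equals x or is at distance greater than ερ from x.

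At least aN > kεN directed edges start in φ⁻¹(x). By Step 1, one of them, say (u,v), is not long for B(x,ρ). Hence φ(v)w = x for every w ∈ W. It follows that xw⁻¹w′ = x for all w, w′ ∈ W.

Given letters s and s′, take w = ps⁻¹ and w′ = ps′, where p is any word of length t−1. Then xss′ = x. So Γ⁺ fixes x. Since Γ⁺ is normal and x lies in the orbit of x₀, it also fixes x₀. ∎

## 5. Proof of Theorem B

Here the short descriptions come from the metric entropy estimate for C^r functions, due to Kolmogorov and Tikhomirov [KT]. In this section actions are on the left.

There are countably many compact smooth manifolds up to diffeomorphism. For each such manifold M, of dimension n, fix a smooth embedding in a Euclidean space. Also fix finitely many smooth maps ψ_j : [0,1]ⁿ → M whose images cover M. For maps f, g : M → M, put

$$\|f\|_r=\max_j\|f\circ\psi_j\|_{C^r},\qquad d_\infty(f,g)=\sup_{x\in M}|f(x)-g(x)|.$$

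Fix M, integers r, L ≥ 1, and a rational K > 1 with K^{n/r} < e^δ. Let 𝒜 be the set of C^r actions α of the free group on M such that:

1. Lip α(w) ≤ LK^{|w|} for every word w;
2. ‖α(s)‖_r ≤ L for every letter s;
3. d_∞(α(s),α(s′)) ≥ 1/L for some letters s, s′.

If all letters act by the same map, then all words of even length act trivially. So every counterexample to Theorem B lies in one of these countably many sets 𝒜. It suffices to show that, almost surely, no member of a fixed 𝒜 satisfies all the relators.

**Few approximate actions.** Let ℓ ≥ 3 and ε = 1/(4ℓL²K^ℓ). Implied constants may depend on m, M, r, L and K, but not on ℓ.

Divide [0,1]ⁿ into O(ε^{−n/r}) cubes whose side is a sufficiently small multiple of ε^{1/r}. On each cube, record the Taylor polynomial of degree r−1 of each α(s)∘ψ_j. Round its coefficients with precision a sufficiently small multiple of ε. By condition 2 and Taylor's theorem, two actions with the same record satisfy d_∞(α(s),α′(s)) ≤ ε for every letter s. The number of records is at most

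$$\exp O\big(\varepsilon^{-n/r}\log(1/\varepsilon)\big)=\exp O\big(\ell^{1+n/r}K^{n\ell/r}\big)=\exp o(e^{\delta\ell}).$$

Choose one representative in 𝒜 for each record that occurs. Let α₀ be the representative of α. Replacing the letters of a word one at a time, and using condition 1, gives

$$d_\infty(\alpha(w),\alpha_0(w))\le\ell LK^\ell\varepsilon=\frac1{4L}\qquad(|w|=\ell).\tag{5}$$

**Each approximate action violates many relators.** Fix α₀, and letters s, s′ as in condition 3. For every word u, the map α₀(u) is surjective, so

$$d_\infty(\alpha_0(su),\alpha_0(s'u))=d_\infty(\alpha_0(s),\alpha_0(s'))\ge1/L.$$

Thus at least one of su and s′u acts at distance at least 1/(2L) from the identity.

This accounts for a proportion at least c = (2m)⁻³ of the admissible words of length ℓ. For unrestricted words that is immediate. In the other two cases, take u reduced of length ℓ−1, with first and last letters outside {s⁻¹, s′⁻¹}. Both su and s′u are then cyclically reduced. There are at least (2m−1)^{ℓ−3} such words u, and at most 2m(2m−1)^{ℓ−1} admissible words.

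**Union bound.** Condition on the stages before stage i, and put ℓ = ℓᵢ. If some α ∈ 𝒜 satisfies every relator of stage i, then by (5) its representative sends all of them within 1/(4L) of the identity. The probability that some representative does this is at most

$$\exp\big(o(e^{\delta\ell})-c\,e^{\delta\ell}\big).$$

Since ℓᵢ ≥ i, this tends to zero uniformly in the conditioning. Hence, almost surely, no member of 𝒜 satisfies all the relators.

Finally, a C^∞ action that is nontrivial on Γ⁺ would satisfy nκ(α) ≥ δr for every r. This contradicts κ(α) < ∞. ∎

## 6. Proof of Theorem C

Let f be a permutation of a set X, and let Y ⊂ X be finite and linearly ordered. A *k-grid for f in Y* is a family of points y_{ab} ∈ Y, for 1 ≤ a,b ≤ k, with f(y_{ab}) ∈ Y and

$$a<a'\Rightarrow y_{ab}<y_{a'b'},\qquad b<b'\Rightarrow f(y_{ab})<f(y_{a'b'}).$$

Its *rows* are obtained by fixing a, and its *columns* by fixing b.

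We use two results from [BGTT].

**(T1)** [BGTT, §3] A group generated by a finite symmetric set S has finite twin-width if there is k with the following property. Every finite subset has a linear order in which right multiplication by each s ∈ S has no k-grid.

**(T2)** [BGTT, §7] There is a finitely generated group Γ₀ with infinite twin-width and decidable word problem, defined by a graphical small cancellation presentation from [Os].

The group Γ₀ is torsion-free. Indeed, it is a direct limit of finitely presented graphical small cancellation groups, and these are torsion-free [Ol2].

### Quasisymmetries have no large grids

The following lemma uses the usual hierarchy of nets; compare the orders studied in [EM]. For subsets of an ordered set, T < T′ means that every point of T precedes every point of T′.

**Lemma 3.** *Every finite subset Y of a D-doubling space has a linear order with the following property. Let 0 < θ < 1, and let E ⊂ Y have positive diameter. If T₁ < … < T_k are subsets of Y that meet E and have diameter at least θ diam E, then k ≤ b(D,θ), a constant depending only on D and θ.*

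*Proof.* Put Y_j = Y for all sufficiently negative integers j. Inductively, let Y_{j+1} be a maximal subset of Y_j with pairwise distances at least 2^{j+1}. Map each point of Y_j to a nearest point of Y_{j+1}.

The composite map π_j : Y → Y_j moves points by less than 2^{j+1}. Its fibres, the *j-cells*, therefore have diameter less than 2^{j+2}. These partitions are nested, so we can order Y in such a way that every cell is an interval.

Choose j with 2^{j+2} ≤ θ diam E < 2^{j+3}. The set π_j(E) is 2^j-separated and has diameter at most (8/θ+4)2^j. So the number of j-cells meeting E is bounded in terms of D and θ.

Each T_a meets one of these cells and is too large to lie inside it. An interval can meet at most two of the T_a without containing them. The bound follows. ∎

**Lemma 4.** *There is k = k(D,η) such that, if X is D-doubling and f⁻¹ is an η-quasisymmetry of X, then f has no k-grid in any finite Y ⊂ X ordered as in Lemma 3.*

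*Proof.* Choose θ ∈ (0,1) with η(2θ) < 1/4. Take k > max{1, b(D,1/2), b(D,θ)}, and suppose that there is a k-grid.

Call the union of a row and a column a *cross*. Let E be a cross of minimum diameter. It has positive diameter and meets every row and every column.

By Lemma 3, some row has diameter less than diam E/2. Applying Lemma 3 to f(E) and the images of the columns gives a column T with diam f(T) < θ diam f(E).

Choose z ∈ T ∩ E, and then e ∈ E with d(fz,fe) ≥ diam f(E)/2. For every y ∈ T,

$$d(z,y)\le\eta(2\theta)\,d(z,e)<\tfrac14\operatorname{diam}E.$$

Thus diam T < diam E/2. The row and the column we have found share a point. They form a cross of diameter less than diam E, a contradiction. ∎

A faithful action need not have a free orbit. As in [BGTT, §6], we pass to tuples in lexicographic order.

**Lemma 5.** *If f has no k-grid in Y, then its diagonal action on Xⁿ has no (2k+1)-grid in the lexicographically ordered set Yⁿ.*

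*Proof.* Take such a grid and delete its four corners. Consider the first coordinate in which the remaining points are not all equal, and let z_{ab} be their values in that coordinate. These values satisfy the grid inequalities with ≤ in place of <.

Call a row or column *inner* if its index is between 2 and 2k. Suppose an inner row has constant value z. Every inner column is squeezed between the two ends of this row, so it has constant value z. Symmetrically, a constant inner column forces every inner row to have that same constant value. In either case all the z_{ab} would be equal. Hence no inner row or column is constant.

Now keep only the z_{ab} with a and b even. Equality between entries of two different rows would force an intermediate row to be constant, and likewise for columns. So all the inequalities are strict, and these points form a k-grid in Y. ∎

Let Γ be a finitely generated group of quasisymmetries of a doubling space X. Choose η valid for a finite symmetric generating set, and let k be given by Lemma 4.

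Given a finite set F ⊂ Γ, choose a tuple x ∈ Xⁿ such that γ ↦ xγ is injective on F. Let Y consist of all coordinates of the tuples xγ with γ ∈ F. Order Y by Lemma 3, and pull back the lexicographic order of Yⁿ to F. By Lemmas 4 and 5, no generator has a (2k+1)-grid in F. By (T1), Γ has finite twin-width. This proves the first assertion of Theorem C.

### A finitely presented group with no actions

By the first assertion and (T2), every quasisymmetric action of Γ₀ on a doubling space has nontrivial kernel. Fix g₀ ∈ Γ₀∖{1}, and form the multiple HNN extension

$$\Gamma_1=\langle\,\Gamma_0,\ t_g\ (g\ne1)\mid t_g^{-1}g\,t_g=g_0\,\rangle .$$

This group is torsion-free and contains Γ₀. It is recursively presented because Γ₀ has decidable word problem.

Every torsion-free group with a recursive presentation on countably many generators embeds in a finitely presented torsion-free group. This is the torsion-preserving form of Higman's theorem; see [Ch]. Embed Γ₁ in such a group H, with generators h₁,…,h_q.

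In H ∗ ⟨z⟩, put y₀ = z and y_j = h_j z for 1 ≤ j ≤ q. These elements generate H ∗ ⟨z⟩. Each pair g₀, y_j freely generates a free group of rank two, because H ∗ ⟨z⟩ = H ∗ ⟨y_j⟩.

Burger and Mozes [BM] construct finitely presented, torsion-free simple groups containing nonabelian free subgroups. For each 0 ≤ j ≤ q, take a copy P_j of such a group. Amalgamate it with H ∗ ⟨z⟩ by identifying a rank-two free subgroup of P_j with ⟨g₀,y_j⟩. The resulting group G is finitely presented, torsion-free and contains Γ₀.

Let G act by quasisymmetries on a doubling space. Some nontrivial element of Γ₀ acts trivially, and hence so does its conjugate g₀. Each P_j is simple and contains g₀, so it acts trivially. The groups P_j generate G, since they contain all the y_j. Thus the action is trivial. ∎

## References

- [AD] G. Arzhantseva, T. Delzant, *Examples of random groups*, preprint, 2008.
- [Ag] I. Agol, *The virtual Haken conjecture*, Doc. Math. 18 (2013).
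- [BDZ] A. Brown, D. Damjanović, Z. Zhang, *C¹ actions on manifolds by lattices in Lie groups*, Compos. Math. 158 (2022).
- [BFH] A. Brown, D. Fisher, S. Hurtado, *Zimmer's conjecture: subexponential growth, measure rigidity, and strong property (T)*, Ann. of Math. 196 (2022).
- [BGTT] É. Bonnet, C. Geniet, R. Tessera, S. Thomassé, *Twin-width VII: Groups*, arXiv preprint, 2022.
- [BM] M. Burger, S. Mozes, *Lattices in product of trees*, Publ. Math. IHÉS 92 (2000).
- [Ch] M. Chiodo, *On torsion in finitely presented groups*, Groups Complex. Cryptol. 6 (2014).
- [EM] A. Erschler, I. Mitrofanov, *Assouad–Nagata dimension and gap for ordered metric spaces*, Comment. Math. Helv. 98 (2023).
- [FS] D. Fisher, L. Silberman, *Groups not acting on manifolds*, Int. Math. Res. Not. (2008); arXiv:0801.0875.
- [Gr] M. Gromov, *Random walk in random groups*, Geom. Funct. Anal. 13 (2003).
- [HK] J. Heinonen, P. Koskela, *Quasiconformal maps in metric spaces with controlled geometry*, Acta Math. 181 (1998).
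- [HP] S. Har-Peled, *A simple proof of the existence of a planar separator*, arXiv preprint, 2011.
- [KT] A. N. Kolmogorov, V. M. Tikhomirov, *ε-entropy and ε-capacity of sets in function spaces*, Uspekhi Mat. Nauk 14 (1959).
- [LM] H. Lee, N. Miller, *Groups with Property (T) and the Zimmer program*, arXiv:2612.17293.
- [Na] A. Navas, *Actions de groupes de Kazhdan sur le cercle*, Ann. Sci. École Norm. Sup. 35 (2002).
- [NS] A. Naor, L. Silberman, *Poincaré inequalities, embeddings, and wild groups*, Compos. Math. 147 (2011); arXiv:1005.4084.
- [Ol1] Y. Ollivier, *A January 2005 invitation to random groups*, Ensaios Mat. 10 (2005).
- [Ol2] Y. Ollivier, *On a small cancellation theorem of Gromov*, Bull. Belg. Math. Soc. Simon Stevin 13 (2006).
- [Or] D. Orlef, *Random groups are not left-orderable*, Colloq. Math. 150 (2017).
- [Os] D. Osajda, *Small cancellation labellings of some infinite graphs and applications*, Acta Math. 225 (2020).
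- [OW] Y. Ollivier, D. Wise, *Cubulating random groups at density less than 1/6*, Trans. Amer. Math. Soc. 363 (2011).
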